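# Optimal quantum state certification under entanglement and memory constraints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many copies of a $d$-dimensional quantum state are needed to test whether it equals a given state or is $\varepsilon$-far from it, when at most $t$ copies can be measured jointly. For adaptively chosen measurements the answer is, up to universal constants,
$$\frac d{\varepsilon^2}+\min\Big\{\frac{d^{3/2}}{t^{1/4}\varepsilon^2},\ \frac{d^2}{t\varepsilon^4}\Big\}$$
for all $d$, all $t$ and all $\varepsilon\le1/4$. For fixed measurements, $d^{3/2}/t^{1/4}$ is replaced by $d^2/\sqrt t$. For intermediate $t$, matching bounds were previously known only for non-adaptive measurements without shared randomness, and only for $\varepsilon\lesssim d^{-2}t^{-3/2}$. We also treat testers with unlimited classical memory and $Q$ qubits of quantum memory that is never reset. Up to logarithmic factors, their copy complexity is given by the displayed formula with $t=Q$.

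**Keywords.** Hypothesis testing, quantum state certification, quantum memory, Fisher information, minimax rates.

## 1. Introduction

State certification is the quantum version of goodness-of-fit testing. A tester receives $n$ copies of an unknown density matrix $\rho$ on $\mathbb C^d$ and must decide between $\rho=\sigma$ and $\|\rho-\sigma\|_1\ge\varepsilon$, where $\sigma$ is known. If all copies can be measured jointly, the problem takes order $d/\varepsilon^2$ copies. If they are measured one at a time, it takes order $d^{3/2}/\varepsilon^2$. Joint measurements require coherent storage, which is expensive, so one would like to know what each intermediate amount of storage buys.

We study two constraints. Under the first, the copies are measured in blocks of size at most $t$. This is a distributed testing problem in which each block is a machine that can communicate only classically. Under the second, the copies arrive in a stream and the tester carries $Q$ qubits from one copy to the next. The resulting measurement can then be entangled across the whole sample.

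Our starting point is the lower bound strategy of Szabó, Vuursteen and van Zanten [21] for Gaussian signal detection with $b$-bit messages. They separate the evidence available within single machines from the evidence obtained by comparing machines. The second part is governed by the Fisher information matrix of the messages, whose trace is limited by the constraint. Against protocols without shared randomness, they place the alternative in the weakest directions of that matrix; see also [1].

We show that the same separation determines the cost of certification. In [21] it is derived from a Gaussian maximization lemma, which we do not use. We obtain it instead for the Laplacian of the power function, and pass to a finite separation $\varepsilon$ by a maximum principle.

### 1.1. Related literature

The unconstrained rate $d/\varepsilon^2$ is due to O'Donnell and Wright [16] and Bădescu, O'Donnell and Wright [3]. For $t=1$, the rate is $d^{3/2}/\varepsilon^2$ with adaptive measurements [6, 10] and $d^2/\varepsilon^2$ with fixed ones [13]. Chen, Cotler, Huang and Li [7] gave the first lower bounds for moderate $t>1$, of order $d^{3/2}/(t\varepsilon^2)$ in the non-adaptive case.

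The closest work is that of Wadhwa and Chen [23], who consider non-adaptive measurements. They show that $d/\varepsilon^2+d^2/(\sqrt t\varepsilon^2)$ copies suffice, with additional logarithmic factors for general $\sigma$, and they record the folklore bound $d/\varepsilon^2+d^2/(t\varepsilon^4)$. Without shared randomness, they prove the first bound optimal when $\varepsilon\lesssim d^{-2}t^{-3/2}$. With shared randomness, they prove the lower bound $d^{3/2}/(t^{1/4}\varepsilon^2)$ when $\varepsilon\lesssim d^{-3/2}t^{-7/4}$. This leaves open the adaptive problem at every accuracy, and the fixed problem outside the high-precision range.

For estimation with block measurements, the optimal tradeoff follows from [11, 12, 15, 18, 19]. We use the unbiased estimator of [18, 19]. The Fisher information bound for a single block, inequality (7.9) below, is known [12, 15]; we include a short proof.

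Lower bounds with limited quantum memory are available for other tasks, including Pauli estimation, purity testing and stabilizer testing [2, 8, 9, 22]. Chen, Li and Liu [11] asked for nontrivial lower bounds once the memory is large enough to hold two copies. Theorem 6.1 gives nearly sharp bounds for certification at every memory size.

### 1.2. Overview of the results and organization

The contributions are the following.

- The copy complexity of certification with adaptive block measurements, up to constants, for all $d$, $t$ and $\varepsilon\le1/4$ (Theorems 3.1 and 3.2).
- The corresponding result for fixed measurements. This removes both the precision restriction and the logarithmic factors from the worst-case bounds of [23].
- The copy complexity with a persistent quantum memory of any size, up to logarithmic factors (Theorem 6.1).

Section 2 defines the models and Section 3 states the results for block measurements. Section 4 constructs the tests, and Section 5 outlines the lower bound argument. Section 6 presents the result on persistent memory. The lower bounds are proved in Section 7, apart from a key lemma that occupies Section 8. Two operator inequalities are deferred to Appendix A.

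### 1.3. Notation

We write $a\lesssim b$ if $a\le Cb$ for a universal constant $C$. Logarithms are natural unless a base is shown. The Schatten norms are $\|\cdot\|_p$, the semidefinite order is $\preceq$, and $\mathrm{SW}$ swaps two copies of $\mathbb C^d$. Partial transposition of the second tensor factor is denoted by $\Gamma$.

We fix an orthonormal basis $(E_a)$ of the traceless Hermitian $d\times d$ matrices. It satisfies
$$\sum_aE_a\otimes E_a=\mathrm{SW}-\mathrm{Id}/d,\qquad \sum_aE_a^2\preceq d\,\mathrm{Id},\qquad \sum_a[E_a,[E_a,E_b]]=2dE_b.$$
For a set $I$ of copies, $J^I(X)=\sum_{i\in I}X^{(i)}$, where $X^{(i)}$ acts as $X$ on copy $i$.

## 2. Problem formulation and setting

Throughout, $d\ge2$ and $0<\varepsilon\le1/4$. The risk of a test $T\in\{0,1\}$ is
$$\mathcal R(\sigma,\varepsilon,T)=\mathbb P_\sigma(T=1)+\sup_{\|\rho-\sigma\|_1\ge\varepsilon}\mathbb P_\rho(T=0).$$
We consider three classes of tests using at most $n$ copies. Classical storage and computation are free in all of them.

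- A *fixed block test*, $T\in\mathcal T_{\rm fix}(n,t)$, applies predetermined measurements (POVMs) to disjoint blocks of at most $t$ copies. Independent randomization of each measurement is allowed, since it can be absorbed into the POVM.
- An *adaptive block test*, $T\in\mathcal T_{\rm ad}(n,t)$, may choose each block size, up to $t$, and each POVM as a function of the earlier outcomes. This includes shared randomness.
- A *memory-bounded test*, $T\in\mathcal T_{\rm mem}(n,Q)$, has a register $\mathcal M=\mathbb C^{2^Q}$ that starts in a fixed pure state. On receiving copy $k$, it applies an instrument with Kraus operators
$$K_{y_k|y_{<k}}:\mathcal M\otimes\mathbb C^d\to\mathcal M,\qquad \sum_{y_k}K_{y_k|y_{<k}}^\dagger K_{y_k|y_{<k}}=\mathrm{Id},$$
and records $y_k$. The decision is a function of $(y_1,\dots,y_n)$.

Using one Kraus operator per outcome loses no generality, because the tester may record the Kraus index. A final measurement of the memory is part of the last instrument.

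In the lower bounds we take all outcome sets to be finite. This too loses no generality. The rejection probability has the form $\operatorname{Tr}(M\rho^{\otimes n})$, and Carathéodory's theorem, applied to one measurement after another, gives a test in the same class with finitely many outcomes and the same $M$.

## 3. Minimax lower and upper bounds for block measurements

Define
$$N_{\rm fix}(t)=\frac d{\varepsilon^2}+\min\Big\{\frac{d^2}{\sqrt t\,\varepsilon^2},\frac{d^2}{t\varepsilon^4}\Big\},\qquad N_{\rm ad}(t)=\frac d{\varepsilon^2}+\min\Big\{\frac{d^{3/2}}{t^{1/4}\varepsilon^2},\frac{d^2}{t\varepsilon^4}\Big\}.$$

**Theorem 3.1 (Lower bounds).** *For every $\alpha\in(0,1)$ there is $c_\alpha>0$, depending only on $\alpha$, with the following property. Let $\bullet\in\{\mathrm{fix},\mathrm{ad}\}$ and $t\ge1$. If $n\le c_\alpha N_\bullet(t)$, then every $T\in\mathcal T_\bullet(n,t)$ satisfies $\mathcal R(\mathrm{Id}/d,\varepsilon,T)>\alpha$.*

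**Theorem 3.2 (Upper bounds).** *For every $\alpha\in(0,1)$ there is $C_\alpha>0$, depending only on $\alpha$, with the following property. Let $\bullet\in\{\mathrm{fix},\mathrm{ad}\}$ and $t\ge1$. If $n\ge C_\alpha N_\bullet(t)$, then for every state $\sigma$ some $T\in\mathcal T_\bullet(n,t)$ satisfies $\mathcal R(\sigma,\varepsilon,T)\le\alpha$.*

At $t=1$ we recover the two single-copy rates. In both classes, the smallest block size that attains the unconstrained rate has order $\min\{d^2,d/\varepsilon^2\}$.

The adaptive rate has an elbow at $t=d^{2/3}\varepsilon^{-8/3}$, provided this value is below $d^2$. Before the elbow it is best to compare different blocks, and adaptive tests outperform fixed ones. After it, averaging a statistic computed within each block is optimal. For constant $\varepsilon$, the adaptive rate is $d^{3/2}/t^{1/4}$ up to $t=d^{2/3}$, then $d^2/t$ up to $t=d$, and $d$ thereafter.

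Non-adaptive tests with shared randomness lie between our two classes. The lower bound $N_{\rm ad}(t)$ applies to them, but we do not claim that they attain it.

## 4. Testing protocols attaining the lower bounds

All three tests estimate the same weighted distance, a regularized $\chi^2$-divergence in the spirit of [3]. Put
$$A=(\sigma+\mathrm{Id}/d)^{-1/2},\qquad\Delta=\rho-\sigma,\qquad W=A\Delta A,\qquad\delta=\operatorname{Tr}(\Delta W)=\|A^{1/2}\Delta A^{1/2}\|_2^2.$$
We have $A^2\preceq d\,\mathrm{Id}$, $A\sigma A\preceq\mathrm{Id}$ and $\operatorname{Tr}A^{-2}=2$. Hölder's inequality and the triangle inequality therefore give
$$\delta\ge\|\Delta\|_1^2/2,\qquad\|W\|_2^2\le d\delta,\qquad\operatorname{Tr}(\rho A\rho A)\le2+2\delta.\tag{4.1}$$

**Lemma 4.1.** *Suppose that for every $\rho$ a statistic $S$ has mean $\delta$ and variance $\lesssim d\delta/n+v$, where $v$ does not depend on $\rho$. Then the test $\mathbf 1\{S\ge\varepsilon^2/4\}$ has risk $\lesssim d/(n\varepsilon^2)+v/\varepsilon^4$.*

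*Proof.* Under the null, $\delta=0$. Under the alternative, $\delta\ge\varepsilon^2/2$, and an error requires $|S-\delta|\ge\delta/2$. Apply Chebyshev's inequality in both cases. ∎

Since $C_\alpha$ can be taken large, we assume $n\ge4d$ in this section.

### 4.1. Comparisons within blocks: construction of $T_{\rm I}$

This is a version of the batched test of [3, 23]. Let $2\le t\le n$, put $G=A\sigma A$, and define the two-copy observable
$$h=(A\otimes A)\mathrm{SW}-G\otimes\mathrm{Id}-\mathrm{Id}\otimes G+\operatorname{Tr}(\sigma G)\,\mathrm{Id}.$$
It has mean $\delta$ and operator norm at most $d+3$. Moreover, $\operatorname{Tr}_2[(\mathrm{Id}\otimes\rho)h]$ equals $W$ plus a multiple of the identity.

On each block, measure $\binom t2^{-1}\sum_{i<j}h_{ij}$. Terms indexed by disjoint pairs are uncorrelated. Terms sharing one index have covariance $\operatorname{Var}_\rho(W)\le d\delta$. The outcome thus has variance $\lesssim d\delta/t+d^2/t^2$. Its average over $\lfloor n/t\rfloor$ blocks satisfies Lemma 4.1 with
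$$v_{\rm I}=d^2/(nt).$$

### 4.2. Fixed comparisons between blocks: construction of $T_{\rm II}$

We use the following result of Pelecanos, Spilecki and Wright [19, Theorem 1.4], in the form stated in [18]. There is a measurement on $t$ copies whose Hermitian output $\hat\rho$ has mean $\rho$ and satisfies
$$\mathbb E\,\hat\rho\otimes\hat\rho=\frac{t-1}t\rho\otimes\rho+\frac1t(\rho\otimes\mathrm{Id}+\mathrm{Id}\otimes\rho)\mathrm{SW}+\frac{\ell_\rho}{t^2}\mathrm{SW}-R_\rho.$$
Here $0\le\ell_\rho\le2\sqrt t$, and $R_\rho$ is a nonnegative combination of matrices $X\otimes X$ with $X$ Hermitian.

Let $t\le n/2$. Average this estimator over $\lfloor n/(2t)\rfloor$ blocks to obtain $\bar\rho$, and put $Z=\bar\rho-\rho$. For Hermitian $O$ and $B,C\succeq0$,
$$\mathbb E(\operatorname{Tr}OZ)^2\lesssim\frac{\operatorname{Tr}(\rho O^2)+\|O\|_2^2/\sqrt t}n,\tag{4.2}$$
$$\mathbb E\operatorname{Tr}(BZCZ)\lesssim\frac{\operatorname{Tr}(B\rho)\operatorname{Tr}C+\operatorname{Tr}B\operatorname{Tr}(C\rho)+\operatorname{Tr}B\operatorname{Tr}C/\sqrt t}n.\tag{4.3}$$
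The terms $-R_\rho$ and $-\rho\otimes\rho/t$ have been dropped, which is allowed because $(\operatorname{Tr}OX)^2$ and $\operatorname{Tr}(BXCX)$ are nonnegative.

Set $\hat W=A(\bar\rho-\sigma)A=W+AZA$. Apply (4.3) with $C=A^2$, first for $B=A\rho A$ and then for $B=A^2$. Together with (4.1) and $n\ge d$, this gives
$$\mathbb E\operatorname{Tr}(\rho\hat W^2)\lesssim d\delta+\frac{d^2+d^3/\sqrt t}n,\qquad\mathbb E\|\hat W\|_2^2\lesssim d\delta+\frac{d^3+d^4/\sqrt t}n.\tag{4.4}$$

Form an independent copy $\bar\rho'$ of $\bar\rho$ from the remaining copies, and let $S=\operatorname{Tr}[\hat W(\bar\rho'-\sigma)]$. This is a weighted, split-sample form of the statistic in [23]. Given $\hat W$, its mean is $\delta+\operatorname{Tr}(WZ)$, which has variance $\lesssim d\delta/n$ by (4.2). Its conditional variance is controlled by (4.2) and (4.4). Hence Lemma 4.1 applies with
$$v_{\rm II}=(d^2+d^4/t)/n^2.$$

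### 4.3. Adaptive comparisons between blocks: construction of $T_{\rm III}$

Compute $\hat W$ as above. Then measure the observable $\hat W$ separately on each of $\lfloor n/2\rfloor$ fresh copies, and let $S$ be the average outcome minus $\operatorname{Tr}(\sigma\hat W)$. Two-stage designs of this kind are familiar from locally private testing [4].

The conditional mean is again $\delta+\operatorname{Tr}(WZ)$, while the conditional variance is now $\lesssim\operatorname{Tr}(\rho\hat W^2)/n$. By (4.4), Lemma 4.1 applies with
$$v_{\rm III}=(d^2+d^3/\sqrt t)/n^2.$$

*Proof of Theorem 3.2.* If $t>n/2$, use $T_{\rm I}$ with block size $\min\{t,n\}$, so that $v_{\rm I}\le2d^2/n^2$. Suppose now that $t\le n/2$. If the first term attains the minimum in $N_\bullet(t)$, use $T_{\rm II}$ in the fixed case and $T_{\rm III}$ in the adaptive case. Otherwise $t\ge2$, and we use $T_{\rm I}$. In every case Lemma 4.1 bounds the risk by a constant times $1/C_\alpha$. ∎

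## 5. Outline of the proof of the lower bounds

Let $\beta(\rho)=\mathbb P_\rho(T=1)$ be the power function. The argument has three steps.

1. If $T$ has small risk, then $\beta$ must be strongly convex somewhere near $\mathrm{Id}/d$, on a subspace of dimension proportional to $d^2$. We find this point by minimizing $\beta$ minus a quadratic. No Taylor remainder arises, so we need no high-precision assumption.
2. A second derivative of $\rho^{\otimes n}$ involves pairs of copies. As in [21], pairs within a block contribute a term that does not depend on the measurement, and pairs in different blocks contribute a term governed by Fisher information. For sequential protocols we absorb both terms into the quantum Fisher information of everything the tester has retained.
3. We bound the trace of this information. In our normalization it is at most of order $n\sqrt t+td$. The first term comes from completed measurements and the second from copies that are still stored. Small risk requires $n(n\sqrt t+td)\gtrsim d^3/\varepsilon^4$, which yields the two branches of $N_{\rm ad}$. For fixed tests we gain more by passing to the weakest directions.

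## 6. Certification with a persistent quantum memory

Theorem 3.1 does not cover testers that keep their memory coherent indefinitely. Such a tester might, for example, maintain a compressed quantum summary of all the copies it has seen. The next theorem shows that this gains at most logarithmic factors over repeatedly filling and measuring the memory.

**Theorem 6.1.** *For every $\alpha\in(0,1)$ there are $c_\alpha,C_\alpha>0$, depending only on $\alpha$, such that the following holds for all $Q\ge1$. If*
$$n\le c_\alpha\frac{N_{\rm ad}(Q)}{\log(d/\varepsilon)},$$
*then every $T\in\mathcal T_{\rm mem}(n,Q)$ has $\mathcal R(\mathrm{Id}/d,\varepsilon,T)>\alpha$. If $n\ge C_\alpha N_{\rm ad}(Q)\log d$, then for every $\sigma$ some $T\in\mathcal T_{\rm mem}(n,Q)$ has $\mathcal R(\sigma,\varepsilon,T)\le\alpha$.*

The upper bound follows from Theorem 3.2 with $t=1+\lfloor Q/\log_2d\rfloor$. Indeed, the memory can hold $t-1$ copies, and $N_{\rm ad}(t)\le N_{\rm ad}(Q)\log_2d$.

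In particular, for states of $m=\log_2d$ qubits, a memory of size polynomial in $m$ improves on single-copy measurements by at most a factor polynomial in $m$ and $\log(1/\varepsilon)$. The unconstrained rate requires $\min\{d^2,d/\varepsilon^2\}$ qubits, up to logarithmic factors.

## 7. Proof of the lower bounds

We work on the set of states
$$\mathcal K=\{\rho:\|\rho-\mathrm{Id}/d\|_\infty\le2\varepsilon/d\}.$$
Their eigenvalues lie in $[1/(2d),2/d]$.

### 7.1. Standard tools

*A monotone norm.* For a state $\xi$ and a Hermitian $X$ supported on the support of $\xi$, let
$$\|X\|_\xi^2=\operatorname{Tr}(\xi^{-1/2}X\xi^{-1/2}X).$$
Its inner product is multiplicative under tensor products. For every quantum channel $\Phi$,
$$\|X\|_1\le\|X\|_\xi,\qquad\|\Phi(X)\|_{\Phi(\xi)}\le\|X\|_\xi.\tag{7.1}$$
The first inequality is Hölder's, and the second is due to Petz [20].

*Entropy.* We write $\mathsf S$ for entropy, $D$ for relative entropy and $\mathsf I$ for mutual information. We use the chain rule, data processing and strong subadditivity [24]. Measuring a Hermitian $X$ and applying the Donsker–Varadhan inequality gives, for states $\eta,\eta'$,
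$$\operatorname{Tr}(\eta X)\le D(\eta\|\eta')+\log\operatorname{Tr}(\eta'e^X).\tag{7.2}$$

*Schur–Weyl duality* (see [16, 17]). On a set $I$ of $L$ copies, let $\Pi_\lambda$ be the isotypic projector of the partition $\lambda\vdash L$, and put $\Lambda=\sum_\lambda\lambda_1\Pi_\lambda$. These projectors are central elements of the permutation algebra, and they commute with every $J^I(X)$.

The content of the box in row $r$ and column $c$ is $c-r$. On the range of $\Pi_\lambda$, the sum of all transpositions equals the sum of the contents of $\lambda$. For an additional copy $j$, the eigenvalues of $X_j=\sum_{i\in I}\mathrm{SW}_{ij}$ on that range are contents of boxes that can be added to $\lambda$. Consequently,
$$X_j\preceq\Lambda,\qquad J^I(vv^\dagger)\preceq\Lambda\ \text{ for unit }v,\qquad\sum_{i\ne i'\in I}\mathrm{SW}_{ii'}\preceq L\Lambda.\tag{7.3}$$
The middle inequality is obtained by compressing the first to the vector $v$ on copy $j$.

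Under $\rho^{\otimes L}$, the variable $\lambda_1$ has the law of the length of the longest weakly increasing subsequence of $L$ independent letters drawn from the spectrum of $\rho$. For $\rho\in\mathcal K$, a union bound gives
$$\mathbb P(\lambda_1\ge k)\le\binom Lk\binom{d+k-1}k\Big(\frac2d\Big)^k\le\Big[2e^2\Big(\frac L{k^2}+\frac L{kd}\Big)\Big]^k.\tag{7.4}$$

### 7.2. Step 1: a maximum principle

The following extremal argument is reminiscent of partial colouring in discrepancy theory [14].

**Lemma 7.1.** *Let $\kappa>0$. Suppose that for every $\rho\in\mathcal K$, every subspace of traceless Hermitian matrices of dimension at least $d^2/8$ contains some $U$ with $\|U\|_2=1$ and $\partial_U^2\beta(\rho)\le\kappa$. Then*
$$\mathcal R(\mathrm{Id}/d,\varepsilon,T)\ge1-4\kappa\varepsilon^2/d.$$

*Proof.* Let $\rho_*$ minimize the polynomial $\beta(\rho)-\kappa\|\rho-\mathrm{Id}/d\|_2^2$ over $\mathcal K$. Consider the span of the eigenvectors of $\rho_*-\mathrm{Id}/d$ whose eigenvalues have modulus less than $2\varepsilon/d$, and let $r$ be its dimension.

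Suppose that $r>d/2$, so that $r\ge2$. The traceless Hermitian matrices supported on this span form a space of dimension $r^2-1\ge d^2/8$. For each unit $U$ in that space, $\rho_*+sU\in\mathcal K$ when $|s|$ is small. Minimality gives $\partial_U^2\beta(\rho_*)\ge2\kappa$, which contradicts the assumption.

Hence $r\le d/2$, and so $\|\rho_*-\mathrm{Id}/d\|_1\ge\varepsilon$. Comparing the objective at $\rho_*$ and at $\mathrm{Id}/d$ gives $\beta(\rho_*)\le\beta(\mathrm{Id}/d)+4\kappa\varepsilon^2/d$. ∎

### 7.3. Step 2: from the Laplacian to Fisher information

Let $\xi_k=\xi_k(\rho)$ be the joint state of the tester's classical and quantum registers after $k$ copies. In each of our models,
$$\xi_k=\Phi_k(\xi_{k-1}\otimes\rho)$$
for channels $\Phi_k$ that do not depend on $\rho$. The support of $\xi_k$ is the same for all positive definite $\rho$, so its derivatives are supported there too.

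At a point $\rho\in\mathcal K$, define
$$\tilde E_a=E_a-\operatorname{Tr}(\rho E_a)\mathrm{Id},\qquad V_a=\rho^{1/2}\tilde E_a\rho^{1/2},\qquad F_k=\sum_a\|\partial_{V_a}\xi_k\|_{\xi_k}^2.$$
The state $\xi_k$ is the image of $\rho^{\otimes k}$ under a channel. By (7.1),
$$F_k\le k\sum_a\|V_a\|_\rho^2\le k\sum_a\operatorname{Tr}(\rho E_a^2)\le kd.\tag{7.5}$$

Every traceless Hermitian $U$ equals $\sum_ag_aV_a$, with $g_a=\operatorname{Tr}(\rho^{-1/2}U\rho^{-1/2}E_a)$. The linear map $U\mapsto g$ has norm at most $2d$. Therefore, for any orthonormal family $(U_b)$ of traceless Hermitian matrices,
$$\sum_b\|\partial_{U_b}\xi_k\|_{\xi_k}^2\le4d^2F_k.\tag{7.6}$$

**Lemma 7.2.** *If $F>0$ and $F_k\le F$ for all $k\le n$ and $\rho\in\mathcal K$, then*
$$1-\mathcal R(\mathrm{Id}/d,\varepsilon,T)\lesssim\varepsilon^2\sqrt{nF/d^3}.$$

*Proof.* Let $(U_b)$ be an orthonormal family as above, and put $\mathcal L_k=\sum_b\partial_{U_b}^2\xi_k$. Then $\mathcal L_0=0$ and
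$$\mathcal L_k=\Phi_k\Big(\mathcal L_{k-1}\otimes\rho+2\sum_b\partial_{U_b}\xi_{k-1}\otimes U_b\Big).$$
The two terms inside $\Phi_k$ are orthogonal at $\xi_{k-1}\otimes\rho$, because $\langle\rho,U_b\rangle_\rho=\operatorname{Tr}U_b=0$. The Gram matrix $(\langle U_b,U_c\rangle_\rho)_{b,c}$ has norm at most $2d$. By (7.1) and (7.6),
$$\|\mathcal L_k\|_{\xi_k}^2\le\|\mathcal L_{k-1}\|_{\xi_{k-1}}^2+32d^3F_{k-1}.\tag{7.7}$$
It follows that
$$\sum_b\partial_{U_b}^2\beta\le\|\mathcal L_n\|_1\le\sqrt{32d^3nF}.$$
If the family has at least $d^2/8$ members, one of the summands is at most $\kappa=8\sqrt{32nF/d}$. Now apply Lemma 7.1. ∎

For the rest of this section, suppose that $\mathcal R(\mathrm{Id}/d,\varepsilon,T)\le\alpha$, and write $\gtrsim_\alpha$ when the constant depends on $\alpha$. Lemma 7.2 and (7.5) already give
$$n\gtrsim_\alpha d/\varepsilon^2.\tag{7.8}$$

### 7.4. Step 3: proof of Theorem 3.1

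*One block.* Consider a POVM $(M_y)$ on a set $I$ of $L$ copies, with outcome law $P$. Define states $\omega_y$ by
$$P(y)\omega_y=(\rho^{1/2})^{\otimes L}M_y(\rho^{1/2})^{\otimes L}.$$
Then $\mathbb E\,\omega_Y=\rho^{\otimes L}$, and the score in direction $V_a$ is $s_a(y)=\operatorname{Tr}[\omega_yJ^I(\tilde E_a)]$.

Let $\gamma_y$ be the sum of the one-copy marginals of $\omega_y$, so that $s_a$ is the centred version of $\operatorname{Tr}(\gamma_YE_a)$. We have $\operatorname{Tr}\gamma_y=L$, and $\|\gamma_y\|_\infty\le\operatorname{Tr}(\omega_y\Lambda)$ by (7.3). By (7.4),
$$\mathbb E\sum_as_a^2\le\mathbb E\operatorname{Tr}\gamma_Y^2\le L\,\mathbb E\lambda_1\lesssim L(\sqrt L+L/d).$$
Using (7.5) instead when $L>d^2$, we obtain for every $L$ that
$$\mathbb E\sum_as_a^2\lesssim L^{3/2}.\tag{7.9}$$

*Adaptive tests.* After $k$ copies, the tester holds the outcomes $y$ of the completed blocks and $j(y)<t$ unmeasured copies. Thus $\xi_k=\bigoplus_yP(y)\rho^{\otimes j(y)}$.

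The derivatives of $P(y)$ and of $\rho^{\otimes j(y)}$ make orthogonal contributions to $F_k$. The scores of successive blocks are martingale differences, and whether a block ends by time $k$ is determined before it is measured. So (7.9) bounds the first contribution by a constant times $k\sqrt t$, and (7.5) bounds the second by $td$. Lemma 7.2 yields
$$n(n\sqrt t+td)\gtrsim_\alpha d^3/\varepsilon^4.$$
Together with (7.8), this gives $n\gtrsim_\alpha N_{\rm ad}(t)$.

*Fixed tests.* The blocks now have fixed sizes $t_l\le t$ and independent outcomes with laws $P_l$. Let $\Xi=\sum_l\Xi_l$ be the Fisher information matrix of the outcomes at $\rho\in\mathcal K$. By (7.6) and (7.9), $\operatorname{Tr}\Xi\lesssim d^2n\sqrt t$.

Take a subspace of dimension $p\ge d^2/8$. Let $(U_b)$ be orthonormal eigenvectors for the $\lceil p/2\rceil$ smallest eigenvalues of the compression of $\Xi$ to that subspace. These eigenvalues are at most $2\operatorname{Tr}\Xi/p\lesssim n\sqrt t$. Let $\Xi'$ and $\Xi_l'$ denote the compressions to the span of the $U_b$, and put
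$$s_l=(\partial_{U_b}\log P_l)_b,\qquad g_l=\sum_b\partial_{U_b}^2P_l/P_l.$$
The product rule separates the within-block terms from the between-block terms:
$$\sum_b\partial_{U_b}^2\beta=\mathbb E\Big[T\Big(\sum_lg_l+\sum_{l\ne l'}\langle s_l,s_{l'}\rangle\Big)\Big].$$
The $g_l$ are independent and centred. Applying (7.7) and (7.5) to block $l$ alone gives $\mathbb Eg_l^2\le32d^4t_l^2$, so $\mathbb E(\sum_lg_l)^2\lesssim d^4nt$. The $s_l$ are also independent and centred, so
$$\mathbb E\Big(\sum_{l\ne l'}\langle s_l,s_{l'}\rangle\Big)^2=2\sum_{l\ne l'}\operatorname{Tr}(\Xi_l'\Xi_{l'}')\le2\|\Xi'\|_2^2\lesssim d^2n^2t.$$
Lemma 7.1 therefore applies with $\kappa$ a constant multiple of $\sqrt{nt}+n\sqrt t/d$. It gives $\sqrt{nt}+n\sqrt t/d\gtrsim_\alpha d/\varepsilon^2$. Together with (7.8), this shows that $n\gtrsim_\alpha N_{\rm fix}(t)$. ∎

### 7.5. Proof of the lower bound in Theorem 6.1

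Put $q=Q+\log^2d$ and $\ell=\log(d/\varepsilon)$. We may assume that $n\le N_{\rm ad}(Q)$, so that $\log(n+d)\lesssim\ell$. Lemma 8.1 below gives $F_k\lesssim(n\sqrt q+qd)\ell$ for all $k\le n$. By Lemma 7.2,
$$n\gtrsim_\alpha\min\Big\{\frac{d^{3/2}}{q^{1/4}\ell^{1/2}\varepsilon^2},\frac{d^2}{q\ell\varepsilon^4}\Big\}.$$
If $Q\ge\log^2d$, then $q\le2Q$. Otherwise $q\le2\log^2d\lesssim\sqrt d$, and both terms are at least a constant times $d^{3/2}/(\ell\varepsilon^2)$. In either case, combining with (7.8) gives $n\gtrsim_\alpha N_{\rm ad}(Q)/\ell$. ∎

## 8. Lemma 8.1: Fisher information under a memory constraint

**Lemma 8.1.** *Let $q=Q+\log^2d$ with $Q\ge1$. For every protocol with $Q$ qubits of memory, every $n$ and every $\rho\in\mathcal K$,*
$$F_n\lesssim(n\sqrt q+qd)\log(n+d).$$

We express $F_n$ as the squared norm of a sum over the copies, and expand that sum along dyadic intervals. Each scale contributes the correlations between neighbouring intervals, and these must pass through the memory. For long intervals, an entropy argument suffices. For short intervals, we must charge the term $qd$ once per scale instead of once per pair, and a partial transposition makes this possible.

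### 8.1. Preparations

If $\sqrt q>d/128$, the lemma follows from (7.5). Assume otherwise, and choose powers of two
$$L_0\in[64q,128q),\qquad L_1\in[d\sqrt q,2d\sqrt q).$$
Then $L_0\le L_1\le d^2$.

We may let the protocol measure further copies without touching its memory. By (7.1), this does not decrease the Fisher information. It therefore suffices to prove
$$F_n\lesssim n\sqrt q\log n\quad\text{when $n\ge L_1$ is a power of two.}\tag{8.1}$$
In this case $qd\le n\sqrt q$.

Let $K_y:(\mathbb C^d)^{\otimes n}\to\mathcal M$ be the composed Kraus operator of the transcript $y$. Write $\tau=\rho^{\otimes n}$, and define the transcript law $P$ and states $\omega_y$ by
$$P(y)\omega_y=\tau^{1/2}K_y^\dagger K_y\tau^{1/2}.$$
Define $\omega_{y_{\le k}}$ on the first $k$ copies in the same way. We use three properties of these states.

**(a)** Each $\omega_{y_{\le k}}$ has rank at most $2^Q$, and hence entropy at most $q$.

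**(b)** $\mathbb E[\omega_Y\mid Y_{\le k}]=\omega_{Y_{\le k}}\otimes\rho^{\otimes(n-k)}$. In particular, $\mathbb E\,\omega_Y=\tau$.

**(c)** For any partition of the copies into $m$ consecutive intervals, there are a law $P'$ and states $\omega'_y$, each a product over the intervals, such that
$$P(y)\omega_y\preceq e^{2qm}P'(y)\omega_y',\qquad\sum_yP'(y)\omega_y'=\tau.$$

Properties (a) and (b) follow directly from the definitions. For (c), let $G_l$ be the composed Kraus operator of interval $l$, acting on the memory and the copies of that interval. Put $M_l=2^{-Q}\operatorname{Tr}_{\mathcal M}(G_l^\dagger G_l)$. Given the earlier outcomes, these operators form a POVM on interval $l$.

Every $X\succeq0$ satisfies $X\preceq2^Q\,\mathrm{Id}_{\mathcal M}\otimes\operatorname{Tr}_{\mathcal M}X$, as one sees by averaging over the $4^Q$ Pauli conjugations of $\mathcal M$. Thus $G_l^\dagger G_l\preceq4^Q\,\mathrm{Id}_{\mathcal M}\otimes M_l$, and induction gives $K_y^\dagger K_y\preceq4^{Qm}\bigotimes_lM_l$. Property (c) follows on setting $P'(y)\omega'_y=\tau^{1/2}(\bigotimes_lM_l)\tau^{1/2}$.

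Next, define a positive semidefinite form on Hermitian operators by
$$\langle X,X'\rangle_*=\mathbb E\operatorname{Tr}\big(\omega_Y^{1/2}X\omega_Y^{1/2}X'\big).$$
By Cauchy–Schwarz and (b), $\|X\|_*^2\le\operatorname{Tr}(\tau X^2)$ and $\langle X,\mathrm{Id}\rangle_*=\operatorname{Tr}(\tau X)$. Extend the form to tuples by summing over components, and write
$$J^I=(J^I(E_a))_a,\qquad\tilde J^I=(J^I(\tilde E_a))_a.$$
Centring is an orthogonal projection, so $\|\tilde J^I\|_*\le\|J^I\|_*$.

With $G=K_y\tau^{1/2}$, the $y$-blocks of $\xi_n$ and $\partial_{V_a}\xi_n$ are $GG^\dagger$ and $G\tilde J_a^{[n]}G^\dagger$. Since $G^\dagger(GG^\dagger)^{-1/2}G=(G^\dagger G)^{1/2}$, we obtain
$$F_n=\|\tilde J^{[n]}\|_*^2.$$

For a power of two $L\le n$, partition the copies into consecutive intervals $I$ of length $L$, and set
$$f(L)=\sum_I\|J^I\|_*^2,\qquad\tilde f(L)=\sum_I\|\tilde J^I\|_*^2.$$
We will prove that
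$$f(L_0)\lesssim n\sqrt q,\tag{8.2}$$
$$f(2L)-f(L)\lesssim n\sqrt q\qquad(L_0\le L<L_1),\tag{8.3}$$
$$\tilde f(2L)-\tilde f(L)\lesssim n\sqrt q\qquad(L_1\le L<n).\tag{8.4}$$
Since $\tilde f(L_1)\le f(L_1)$ and $F_n=\tilde f(n)$, these three bounds imply (8.1).

Finally, let $\psi_y=\sum_x\omega_y^{1/2}|x\rangle\otimes|x\rangle$ be the canonical purification of $\omega_y$ on two replicas of the sample. Its marginals are $\omega_y$ and $\omega_y^{\mathsf T}$, and
$$\langle X,X'\rangle_*=\mathbb E\langle\psi_Y|X\otimes X'^{\mathsf T}|\psi_Y\rangle,\qquad D(\psi_y\psi_y^\dagger\,\|\,\omega_y\otimes\omega_y^{\mathsf T})=2\mathsf S(\omega_y)\le2q.\tag{8.5}$$

### 8.2. Short intervals

*Truncation.* Let $|I|=L\in[L_0,L_1]$. Let $\Pi^I$ project onto $\{\Lambda\le L/\sqrt q\}$, and put $\hat J_a^I=J_a^I\Pi^I$. For $k>L/\sqrt q$, the bracket in (7.4) is at most $2e^2(1/64+1/128)<e^{-1}$. Hence
$$\operatorname{Tr}[\tau(\mathrm{Id}-\Pi^I)]\le e^{-64\sqrt q}\le d^{-64}.$$
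Also, $\sum_a(J_a^I)^2\preceq L^2d\,\mathrm{Id}\preceq d^5\,\mathrm{Id}$. Thus $\|J^I\|_*^2$ and $\|\hat J^I\|_*^2$ are at most $d^5$, while $\|J^I-\hat J^I\|_*^2\le d^{-59}$. Replacing $J$ by $\hat J$ therefore changes each inner product by at most one. The total error at any scale is at most $n$, so it suffices to bound the truncated inner products.

*Partial transposition.* Let $I_1,\dots,I_r$ be disjoint intervals of length $L$, and let $I'_1,\dots,I'_r$ be another such family. On the two replicas, put
$$S_k=\sum_a\hat J_a^{I_k}\otimes\hat J_a^{I_k'},\qquad H=\sum_kS_k.$$
The $S_k$ act on disjoint tensor factors, and each map $X\mapsto J^I(X)\Pi^I$ preserves commutators. Apply Lemma A.1 to each $S_k$ with $\theta=1/d$, and take tensor products. With $c_0=1-e^{-1}$, this gives
$$e^{c_0H^\Gamma/d}\preceq(e^{H/d})^\Gamma.$$
Combining this inequality with (7.2) and (8.5), we obtain
$$c_0\sum_k\langle\hat J^{I_k},\hat J^{I_k'}\rangle_*\le2qd+d\,\mathbb E\log\operatorname{Tr}[(\omega_Y\otimes\omega_Y)e^{H/d}].\tag{8.6}$$

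*Proof of (8.2).* Let $I_k=I_k'$ run through the partition into intervals of length $L=L_0$. In the notation of (7.3), with $j$ ranging over the interval in the second replica,
$$S_k=\Big(\sum_jX_j-\frac{L^2}d\,\mathrm{Id}\Big)(\Pi^{I_k}\otimes\Pi^{I_k'})\preceq\frac{L^2}{\sqrt q}\,\mathrm{Id}.$$
Hence $H\preceq128n\sqrt q\,\mathrm{Id}$, and (8.6) gives (8.2).

*Proof of (8.3).* Let $I_k,I'_k$ be the two halves of the $k$th interval of length $2L$, so that $r=n/(2L)$. Then $f(2L)-f(L)=2\sum_k\langle J^{I_k},J^{I'_k}\rangle_*$.

Put $u=\sqrt q/L$. Since $L\le L_1/2$, we have $u\ge1/d$, and Jensen's inequality gives
$$d\log\operatorname{Tr}[(\omega_y\otimes\omega_y)e^{H/d}]\le u^{-1}\log\operatorname{Tr}[(\omega_y\otimes\omega_y)e^{uH}].\tag{8.7}$$

Apply (c) to the $2r$ intervals of length $L$. These intervals are all distinct and $\omega'_y$ is a product over them. Therefore
$$\operatorname{Tr}[(\omega'_y\otimes\omega'_y)e^{uH}]=\operatorname{Tr}(\omega_y'B),$$
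where $B=\bigotimes_ke^{uS_k}$ is now regarded as an operator on a single replica. It follows that
$$\log\operatorname{Tr}[(\omega_y\otimes\omega_y)e^{uH}]\le8rq+\log\frac{P'(y)}{P(y)}+\log\Big[\frac{P'(y)}{P(y)}\operatorname{Tr}(\omega'_yB)\Big].$$
Take expectations under $P$ and apply Jensen's inequality to each logarithm. The middle term contributes at most zero. By (c) and Lemma A.2, the last term contributes at most
$$\log\operatorname{Tr}(\tau B)\le r\log(1+e^{6q})\le7rq.$$
By (8.7), the right-hand side of (8.6) is at most $2qd+15rq/u\lesssim n\sqrt q$. This proves (8.3).

### 8.3. Long intervals

Here we use superadditivity of mutual information, as in information-theoretic proofs of de Finetti theorems [5].

Let $I,I'$ be the left and right halves of an interval of length $2L$, with $L\ge L_1$. Consider the joint state of the transcript $Y$ and the purification $\psi_Y$. Let $\mathsf A$ be the copies $I$ in the first replica and $\mathsf B$ the copies $I'$ in the second. Write $\eta$ for the state of $\mathsf{AB}$, averaged over $Y$. Its marginals are $\rho^{\otimes L}$ and $(\rho^{\mathsf T})^{\otimes L}$.

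Let $Y'$ be the transcript up to the end of $I$. By (b), $\mathsf B$ is independent of $Y'$. Hence
$$\mathsf I(\mathsf A:\mathsf B)\le\mathsf I(\mathsf A:\mathsf B\mid Y')\le\mathsf I(\mathsf A:Y\mid Y')+\mathsf I(\mathsf A:\mathsf B\mid Y)\le3q.$$
For the last step, enlarge $\mathsf A$ in the first term to all copies up to the end of $I$. By (a) and (b), that term is at most $\mathbb E\,\mathsf S(\omega_{Y'})\le q$. The second term is at most $2q$ by (8.5). Since both marginals of $\eta$ are product states, two applications of strong subadditivity give
$$\sum_{i\in I,\,j\in I'}D(\eta_{ij}\,\|\,\rho\otimes\rho^{\mathsf T})\le3q.\tag{8.8}$$

With $\Omega=\sum_{x=1}^d|x\rangle|x\rangle$, put
$$h=\sum_a\tilde E_a\otimes\tilde E_a^{\mathsf T}=\Omega\Omega^\dagger-\rho\otimes\mathrm{Id}-\mathrm{Id}\otimes\rho^{\mathsf T}+\operatorname{Tr}(\rho^2)\,\mathrm{Id}.$$
Then $h\preceq(d+1)\mathrm{Id}$ and $\|h-\Omega\Omega^\dagger\|_\infty\le2$. Under $\rho\otimes\rho^{\mathsf T}$, the observable $h$ has mean zero and second moment at most $2d\operatorname{Tr}\rho^2+8\le12$.

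Take $u=\sqrt q/(2L)\le1/(2d)$. Since $e^x\le1+x+x^2$ for $x\le1$, we have $\log\operatorname{Tr}[(\rho\otimes\rho^{\mathsf T})e^{uh}]\le12u^2$. By (7.2), (8.5) and (8.8),
$$\langle\tilde J^I,\tilde J^{I'}\rangle_*=\sum_{i,j}\operatorname{Tr}(\eta_{ij}h)\le\frac{3q}u+12uL^2=12L\sqrt q.$$
Summing over the $n/(2L)$ pairs proves (8.4), and with it Lemma 8.1. ∎

## Appendix A. Two operator inequalities

**Lemma A.1.** *Let $A_a$ and $B_a$ be the Hermitian operators representing $E_a$ in two finite-dimensional unitary representations of $\mathfrak{su}(d)$. Put $S=\sum_aA_a\otimes B_a$. Then, for all $\theta\ge0$,*
$$\exp\Big(\frac{1-e^{-d\theta}}d\,S^\Gamma\Big)\preceq(e^{\theta S})^\Gamma.$$

*Proof.* Write $A_a$ for $A_a\otimes\mathrm{Id}$ and $\bar B_a$ for $\mathrm{Id}\otimes B_a^{\mathsf T}$. Put
$$R=S^\Gamma=\sum_aA_a\bar B_a,\qquad O=O_\theta=(e^{\theta S})^\Gamma,\qquad C=\sum_aA_a^2.$$
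The operator $S$ commutes with the Casimir operator $C$ and with each $A_a+\mathrm{Id}\otimes B_a$. After partial transposition, these relations become $[C,O]=0$ and $[A_a,O]=[\bar B_a,O]$. Therefore
$$\frac{\mathrm dO}{\mathrm d\theta}=\sum_aA_aO\bar B_a=RO-\sum_aA_a[A_a,O]=RO+\mathcal D(O),$$
where
$$\mathcal D(X)=\sum_aA_aXA_a-\tfrac12(CX+XC)=-\tfrac12\sum_a[A_a,[A_a,X]].$$
Both $\mathrm dO/\mathrm d\theta$ and $\mathcal D(O)$ are Hermitian. So $RO$ is Hermitian, which means that $R$ and $O$ commute. It follows that $O_\theta=e^{\theta\mathcal G}(\mathrm{Id})$, where
$$\mathcal G(X)=\tfrac12(RX+XR)+\mathcal D(X).$$

The map $\mathcal G$ is self-adjoint for the Hilbert–Schmidt inner product. It has the form $X\mapsto NX+XN+\sum_aA_aXA_a$ with $N$ Hermitian, so $e^{\theta\mathcal G}$ preserves positivity by Trotter's formula. Moreover, $\mathcal G(\mathrm{Id})=R$ and $\mathcal G(R)=R^2-dR$, the latter by the double commutator identity of Section 1.3.

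Fix a unit vector $v$, and let $\zeta_\theta=e^{\theta\mathcal G}(vv^\dagger)$. This operator is positive semidefinite and nonzero. Put $z(\theta)=\operatorname{Tr}\zeta_\theta=\langle v|O_\theta|v\rangle>0$ and $w=z'/z$. Then $z'=\operatorname{Tr}(\zeta_\theta R)$ and $z''=\operatorname{Tr}[\zeta_\theta(R^2-dR)]$, so
$$w'=\operatorname{Var}_{\zeta_\theta/z}(R)-dw\ge-dw.$$
Thus $w(\theta)\ge e^{-d\theta}\langle v|R|v\rangle$. Integrating gives
$$\log\langle v|O_\theta|v\rangle\ge\frac{1-e^{-d\theta}}d\langle v|R|v\rangle.$$
The lemma follows by letting $v$ run through a common eigenbasis of $R$ and $O_\theta$. ∎

**Lemma A.2.** *Let $\rho\in\mathcal K$ and $u\ge1/d$. Let $I,I'$ be disjoint sets of $L$ copies, and let $\Pi,\Pi'$ be their projectors onto $\{\Lambda\le1/u\}$. Then $S=\sum_aJ^I(E_a)\Pi\otimes J^{I'}(E_a)\Pi'$ satisfies*
$$\operatorname{Tr}(\rho^{\otimes2L}e^{uS})\le1+e^{6u^2L^2}.$$

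*Proof.* For $j\in I'$ let $X_j=\sum_{i\in I}\mathrm{SW}_{ij}$, and put $S_1=\sum_jX_j\Pi$. The operators $\sum_jX_j$, $\Pi$ and $\Pi'$ commute. On the range of $\Pi\Pi'$ we have $S=S_1-(L^2/d)\mathrm{Id}$, and on its complement $S=0$. Hence $e^{uS}\preceq\mathrm{Id}+e^{uS_1}$.

Let $z=\operatorname{Tr}(\rho^{\otimes2L}e^{uS_1})$. Since $S_1$ is a linear combination of permutations, it commutes with $\rho^{\otimes2L}$, and $\eta=\rho^{\otimes2L}e^{uS_1}/z$ is a state. By strong subadditivity and (7.2),
$$\begin{aligned}\log z&=u\operatorname{Tr}(\eta S_1)-D(\eta\,\|\,\rho^{\otimes2L})\\&\le\sum_{j\in I'}\big[u\operatorname{Tr}(\eta_{Ij}X_j\Pi)-D(\eta_{Ij}\,\|\,\eta_I\otimes\rho)\big]\\&\le\sum_{j\in I'}\log\operatorname{Tr}[(\eta_I\otimes\rho)e^{uX_j\Pi}].\end{aligned}$$
By (7.3), $uX_j\Pi\preceq\mathrm{Id}$. Each summand is therefore at most $\operatorname{Tr}[(\eta_I\otimes\rho)(uX_j\Pi+u^2X_j^2\Pi)]$. Now
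$$\operatorname{Tr}_j(\rho^{(j)}X_j)=J^I(\rho)\preceq\frac{2L}d\,\mathrm{Id},\qquad\operatorname{Tr}_jX_j^2=Ld\,\mathrm{Id}+\sum_{i\ne i'}\mathrm{SW}_{ii'}\preceq L(d\,\mathrm{Id}+\Lambda).$$
Using $\rho\preceq(2/d)\mathrm{Id}$ in the quadratic term, we bound each summand by
$$\frac{2uL}d+\frac{2u^2L}d\Big(d+\frac1u\Big)\le6u^2L.$$
Hence $\log z\le6u^2L^2$. ∎
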